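\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\conv}{conv}

\begin{document}
\title{Arbitrary distortion of uniformly convex Banach lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every separable infinite dimensional uniformly convex Banach lattice is arbitrarily distortable. This answers, for separable spaces, a question of B. Maurey, who obtained the conclusion for a subspace. The same holds for every separable infinite dimensional quotient of a subspace of a complex interpolation space with a Hilbert space as one endpoint, or of a superreflexive space with an unconditional finite dimensional decomposition.
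\end{abstract}
\maketitle

\section*{Introduction}

An infinite dimensional Banach space $(X,\|\cdot\|)$ is \emph{$\lambda$-distortable} if it has an equivalent norm $|\cdot|$ such that
\[
\sup\{|x|/|y| : x,y\in Y,\ \|x\|=\|y\|=1\}\ge\lambda
\]
for every infinite dimensional subspace $Y$. It is \emph{arbitrarily distortable} if this happens for every $\lambda$. R. C. James \cite{J1} showed that $c_0$ and $\ell_1$ are not $\lambda$-distortable for any $\lambda>1$. The first arbitrarily distortable space is due to Th. Schlumprecht \cite{S}, and E. Odell and Th. Schlumprecht \cite{OS} used it to prove that $\ell_p$ is arbitrarily distortable for $1<p<\infty$. Building on this and on work of V. D. Milman and N. Tomczak-Jaegermann \cite{MT}, B. Maurey \cite{M} and N. Tomczak-Jaegermann \cite{TJ} obtained the following results.

a) An asymptotic $\ell_p$ space with an unconditional basis and nontrivial type is arbitrarily distortable \cite{M}. So is every hereditarily indecomposable space \cite{TJ}.

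b) Every infinite dimensional space of nontrivial type \emph{contains} an arbitrarily distortable subspace \cite{M,TJ}.

The passage to a subspace in b) is an essential part of the method. A space may have continuum many subspaces with unrelated asymptotic structures, and a distortion of the space itself has to deal with all of them through one norming. Maurey ends \cite{M} by raising this point: ``If $X$ is a uniformly convex Banach lattice, is it arbitrarily distortable? We did not exactly prove this, even for a space with unconditional basis.'' We know of no later answer in either case. Our main result is the following.

\begin{thm*}
Let $X$ be a separable infinite dimensional Banach space isomorphic to a quotient of a subspace of one of the following spaces.

\noindent (1) A superreflexive Banach lattice.

\noindent (2) A complex interpolation space $[X_0,H]_\theta$, where $X_0$ is arbitrary, $H$ is a Hilbert space and $0<\theta<1$.

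\noindent (3) A superreflexive space with an unconditional finite dimensional decomposition.

\noindent Then $X$ is arbitrarily distortable.
\end{thm*}

In particular, the following spaces are arbitrarily distortable as soon as they are infinite dimensional.

c) Separable uniformly convex Banach lattices, among them $L_p[0,1]$ ($1<p<\infty$), and all uniformly convex spaces with an unconditional basis.

d) The Schatten classes $S_p$ and, by the interpolation theorem of \cite{Ko}, the noncommutative $L_p$ spaces of von Neumann algebras with separable predual ($1<p<\infty$).

The proof has three ingredients. The first has a parallel in the classification of Tsirelson type spaces by J. Lopez-Abad and A. Manoussakis \cite{LM}. There one makes the families of finite sets homogeneous by a Ramsey argument, and then uses that a bounded defect at each node of a tree analysis is absorbed at the next level. It reaches the root as one bounded defect, whatever the height of the tree \cite[Proposition 2.1]{LM}. A similar effect occurs here, in spaces whose norm comes with no tree. The intervals ending at a coordinate $t$, arranged by the norm that a vector $y$ has on them, play the role of a branch, and we define a walk from the leaf $t$ to the root. For two vectors these branches typically differ by a bounded shift at every level. The shifts are absorbed, so the last level visited before the root is the same up to a bounded error. Long sums push this level as far as we wish. This gives almost independent sets which, taken together, meet every subspace.

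The second ingredient replaces the asymptotic $\ell_p$ hypothesis. A norming functional, or a lifting, of $z_{s_1}+\dots+z_{s_n}$ depends on all the indices at once. We show that it may be taken to be a sum of $n$ terms, each depending on one index only, at a cost independent of $n$. This combines Ramsey's theorem, an averaging argument in the manner of A. Brunel and L. Sucheston \cite{BS}, and G. Pisier's work on holomorphic semigroups \cite{P2}. The third ingredient is a version of the rapidly increasing sequences of \cite{S,GM,OS}. We do not use Schlumprecht's space or the distortion of $\ell_2$.

Section 1 fixes the notation and introduces gradings. In Section 2 we construct a grading from an unconditional decomposition. Section 3 contains the reduction to one index, and uses it to carry gradings to other spaces. In Section 4 we distort graded spaces and prove the theorem.

\section{Basic facts}

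Spaces are real, and a complex space is regarded as a real one. We write $B_X$ for the closed unit ball of $X$. The letters $M,N$ denote infinite subsets of $\N=\{1,2,\dots\}$, and $[M]^n$ is the family of sets $s=\{s_1<\dots<s_n\}\subseteq M$. For finite sets, $A<B$ means $\max A<\min B$. We use Ramsey's theorem in the form that a finite colouring of $[M]^n$ is constant on some $[N]^n$.

Superreflexivity passes to subspaces, quotients and duals, and it is equivalent to the existence of an equivalent uniformly convex norm \cite{En}. By \cite{J2}, for every superreflexive space there are $c>0$ and $q<\infty$ such that
\begin{equation}\label{james}
\Big\|\sum_i x_i\Big\|\ge c\Big(\sum_i\|x_i\|^q\Big)^{1/q}
\end{equation}
for every finite sequence $(x_i)$ which is \emph{$2$-basic}, that is, basic with constant at most $2$. By Mazur's argument, vectors picked one after another, sufficiently far along seminormalized weakly null sequences, form a $2$-basic sequence.

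\begin{defn}
An \emph{array} in $X$ is a family $u=(u^i_k)_{i\le n,\,k\in M}$ whose \emph{rows} $(u^i_k)_{k\in M}$ are weakly null. For $s\in[M]^n$ we put
\[
u_s=u^1_{s_1}+\dots+u^n_{s_n}.
\]
The \emph{size} of $u$ is $\sup_s\|u_s\|$ and its \emph{mesh} is $\sup_{i,k}\|u^i_k\|$. For a single sequence $(z_k)$ we write $z_s=\sum_{k\in s}z_k$.
\end{defn}

An array of bounded size has few large rows. The first step of the proof is the usual suppression unconditionality of weakly null arrays \cite{HO}.

\begin{lem}\label{mesh}
Let $X$ be superreflexive and $\eta>0$. There is $m\in\N$ such that every array of size at most $1$ in $X$ can be given size at most $2$ and mesh at most $\eta$ by restricting it to an infinite set and replacing at most $m$ rows by zero.
\end{lem}

\begin{proof}
Choose $N\subseteq M$ so that for all consecutive $k<k'$ in $N$ and all $i$, some convex combination of $\{u^i_l:l\in M,\ k\le l<k'\}$ has norm at most $1/n$. Let $s\in[N]^n$ and $I\subseteq\{1,\dots,n\}$. Averaging the indices outside $I$ with these coefficients gives $\|\sum_{i\in I}u^i_{s_i}\|\le2$.

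We may assume that in each row either all the norms are at most $\eta$ or all exceed $\eta$. Let $I$ be the set of rows of the second kind. Choosing $s$ so that $(u^i_{s_i})_{i\in I}$ is $2$-basic, we get $c\eta(\#I)^{1/q}\le 2$ from \eqref{james}. Replace these rows by zero.
\end{proof}

The next notion isolates what is needed to distort a space.

\begin{defn}
A \emph{grading} of $X$ is a family of symmetric sets $R_{a,b}\subseteq X$, indexed by the integers $1\le a\le b$, with the following properties.

\noindent (G1) For every $\eps>0$ there are $L,a_0\in\N$ such that $\|y_1+\dots+y_L\|\le\eps L$ whenever $y_l\in R_{a_l,b_l}$, $a_1\ge a_0$ and $a_{l+1}\ge2b_l$ for $l<L$.

\noindent (G2) For every $a$ there is $\eta>0$ such that for every array $(u^i_k)_{i\le n,\,k\in M}$ of size at most $1$ and mesh at most $\eta$ there are $b\ge a$ and $N\subseteq M$ with $u_s\in R_{a,b}$ for all $s\in[N]^n$.
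\end{defn}

\section{Walks for unconditional decompositions}

The goal of this section is to construct a grading of a superreflexive space $E$ with an unconditional finite dimensional decomposition. We renorm $E$ so that the decomposition is $1$-unconditional. Supports refer to this decomposition, $Ay$ is the restriction of $y$ to $A\subseteq\N$, and $\min\emptyset=\infty$. Since $E$ has nontrivial type and cotype, there are $C$ and $1<p\le q<\infty$ such that
\begin{equation}\label{pq}
C^{-1}\Big(\sum_l\|y_l\|^q\Big)^{1/q}\le\Big\|\sum_l y_l\Big\|\le C\Big(\sum_l\|y_l\|^p\Big)^{1/p}
\end{equation}
for disjointly supported $y_l$. In this section $y$ and $y'$ are finitely supported vectors of $B_E$.

We measure norms with the decreasing bijection $\vp:[0,1]\to[0,\infty]$ given by
\[
\vp(x)=\log\log(e/x).
\]
One may think of $\vp(\|Iy\|)$ as the level of the interval $I$ in a tree analysis of $y$. Outside a negligible set, no other vector places an interval at a much smaller level.

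\begin{lem}\label{compare}
For every $\eps>0$ there is $\kappa>0$ such that, for all $y,y'$, the union $U$ of the finite intervals $I$ with $\vp(\|Iy\|)>\vp(\|Iy'\|)+\kappa$ satisfies $\|Uy\|\le\eps$.
\end{lem}

\begin{proof}
Put $\Lambda=e^\kappa$. For each such interval $Iy'\ne0$ and $\|Iy\|<e(\|Iy'\|/e)^\Lambda$. For $j\ge1$ let $\mathcal I_j$ be the family of those intervals for which $e^{-j}<\|Iy'\|\le e^{1-j}$. They satisfy $\|Iy\|\le e^{1-j\Lambda}$. A minimal subfamily covering $\supp y\cap\bigcup\mathcal I_j$ splits into two families of pairwise disjoint intervals. By \eqref{pq} applied to $y'$, each has at most $(Ce^j)^q$ members. Hence
\[
\|Uy\|\le\sum_{j\ge1}2(Ce^j)^q e^{1-j\Lambda},
\]
which tends to $0$ as $\Lambda\to\infty$.
\end{proof}

\subsection{Absorption of bounded errors}

\begin{defn}
For $t\in\supp y$ and real $x\ge0$ put
\[
\pi_{y,t}(x)=\min_{1\le j\le t}\Big(\vp(\|[j,t]y\|)+\tfrac12\max\{x-j,0\}\Big).
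\]
The \emph{$y$-walk from $t$} is the sequence given by $x_0=t$ and $x_{l+1}=\pi_{y,t}(x_l)$.
\end{defn}

Roughly, the walk reads $x_l$ as a position and moves to the level of the interval $[x_l,t]$. The second summand makes $\pi_{y,t}$ Lipschitz with constant $1/2$. Colouring an object by the trace of a descending walk is a familiar device in partition calculus; see \cite{To}. Part (a) below resembles the absorption principle of \cite{LM}.

\begin{lem}\label{walk}
(a) Let $t\in\supp y\cap\supp y'$, and suppose that
\[
|\vp(\|[j,t]y\|)-\vp(\|[j,t]y'\|)|\le\kappa\qquad(1\le j\le t).
\]
Then the two walks from $t$ satisfy $|x_l-x'_l|\le2\kappa$ for every $l$.

\noindent (b) Let $t\in\supp y$ and $\vp(\|[1,t]y\|)<d\le\min\supp y$. Then the $y$-walk from $t$ is eventually smaller than $d$, and it has at most one term in $[d,\min\supp y]$.
\end{lem}

\begin{proof}
(a) We have $x_0=x_0'$ and $|x_{l+1}-x'_{l+1}|\le\kappa+\frac12|x_l-x'_l|$.

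(b) Put $m=\min\supp y$ and $x_*=\vp(\|[1,t]y\|)$. Always $\pi_{y,t}\ge x_*$, and the choice $j=m$ gives equality on $[0,m]$. So $x_*$ is the fixed point of the contraction $\pi_{y,t}$, and the walk converges to it. All the terms after the first one in $[0,m]$ are equal to $x_*$.
\end{proof}

\subsection{Separation and existence}

\begin{defn}
We call $y$ an \emph{$(a,b)$-vector} if $\min\supp y\ge b$ and $\|Ay\|\le1/a$, where $A$ is the set of those $t\in\supp y$ whose $y$-walk has no term in $[a,b]$.
\end{defn}

Vectors with well separated parameters are almost disjoint.

\begin{prop}\label{sep}
For every $\delta\in(0,1)$ there is $a_0$ with the following property. If $y$ is an $(a,b)$-vector, $y'$ is an $(a',b')$-vector, $a\ge a_0$ and $a'\ge2b$, then there are disjoint sets $G,G'$ with $\|y-Gy\|\le\delta$ and $\|y'-G'y'\|\le\delta$.
\end{prop}

\begin{proof}
Let $\kappa$ be given by Lemma \ref{compare} for $\delta/3$. Take $a_0>4\kappa$ such that $1/a_0\le\delta/3$ and $\vp^{-1}(a_0/2)\le\delta/3$. Let $G$ be the set of those $t\in\supp y$ whose $y$-walk meets $[a,b]$ and for which $\vp(\|Iy\|)\le\vp(\|Iy'\|)+\kappa$ for every finite interval $I\ni t$. Define $G'$ in the same way with the roles exchanged, adding the requirement $\vp(\|[1,t]y'\|)<a/2$. This requirement removes an initial segment of $y'$ of norm at most $\delta/3$, so both norm estimates hold.

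Suppose that $t\in G\cap G'$. By Lemma \ref{walk}(a), the $y'$-walk from $t$ comes within $2\kappa<a/2$ of $[a,b]$, so it has a term in $[a/2,a')$. It has another term in $[a',b']$. As $b'\le\min\supp y'$, this contradicts Lemma \ref{walk}(b) with $d=a/2$.
\end{proof}

Sparse sums of small blocks are $(a,b)$-vectors, whatever the inner structure of the blocks.

\begin{prop}\label{exist}
Let $(y^i_k)_{i\le n,\,k\in M}$ be an array of size at most $1$ and mesh at most $\vp^{-1}(a)$. Suppose that $\supp y^i_k\subseteq I_k$, where the $I_k$ are successive finite intervals. Then there are $b\ge a$ and $N\subseteq M$ such that $y_s$ is an $(a,b)$-vector for every $s\in[N]^n$.
\end{prop}

\begin{proof}
Put $\eps=1/(2an)$ and $d=\vp(\eps)$. Let $H(y)=\{t\in\supp y:\|[1,t]y\|>\eps\}$, so that $\|y-H(y)y\|\le\eps$. For a real interval $J$, let $H(y,J)$ be the set of those $t\in H(y)$ whose $y$-walk meets $J$, and put $\nu(y,J)=\|H(y,J)y\|$. Shrinking $M$, we assume that $\lim_k\nu(y^i_k,(h,h'])$ exists for all $i$ and all integers $h<h'$.

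\begin{claim}
There is an integer $h\ge\max\{a,d\}$ such that $\lim_k\nu(y^i_k,(h,h'])<\eps$ for all $i$ and all $h'>h$.
\end{claim}

\begin{proof}[Proof of Claim]
Otherwise there are $i$ and disjoint bounded intervals $J_1,J_2,\dots$ in $[d,\infty)$ with $\lim_k\nu(y^i_k,J_l)\ge\eps$. Fix $L$. For large $k$ the intervals $J_1,\dots,J_L$ lie below $\min I_k$, so the sets $H(y^i_k,J_l)$, $l\le L$, are disjoint by Lemma \ref{walk}(b). The restriction of $y^i_k$ to each has norm at least $\eps/2$. For large $L$ this contradicts \eqref{pq}.
\end{proof}

Let $b=\lceil h+2d\rceil$. We choose the elements $k$ of $N$ recursively. Let $m_k$ be the maximum of the intervals $I_l$ for the previously chosen $l$, with $m_k=0$ at the first step, and put $h_k=m_k+2a+b$. By the Claim we can take $k$ so large that
\[
\min I_k>h_k\qquad\text{and}\qquad\nu(y^i_k,(h,h_k])\le\eps\quad(i\le n).
\]

Fix $s\in[N]^n$ and $i\le n$, put $k=s_i$, and let $t\in H(y^i_k)\setminus H(y^i_k,(h,h_k])$. Denote by $(x_l)$ the $y^i_k$-walk from $t$ and by $(x'_l)$ the $y_s$-walk from $t$. The first starts above $h_k$, avoids $(h,h_k]$ and is eventually below $d$. So for some $l$ we have $x_l>h_k$ and $x_{l+1}\le h$.

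If $m_k<j\le t$, then $[j,t]y_s=[j,t]y^i_k$. If $j\le m_k$, both vectors have norm in $(\eps,1]$. Thus Lemma \ref{walk}(a) applies with $\kappa=d$, and gives
\[
x'_l>m_k+2a,\qquad x'_{l+1}\le b.
\]
Every term in the minimum defining $x'_{l+1}=\pi_{y_s,t}(x'_l)$ is at least $a$. Indeed, $\frac12(x'_l-j)\ge a$ if $j\le m_k$, and $\|[j,t]y_s\|\le\|y^i_k\|\le\vp^{-1}(a)$ if $j>m_k$. Hence $x'_{l+1}\in[a,b]$.

The coordinates that we excluded carry a part of $y_s$ of norm at most $2\eps n=1/a$. Also $\min\supp y_s\ge b$.
\end{proof}

\begin{thm}\label{ufdd}
The sets $R_{a,b}=\{2y+x: y\text{ is an $(a,b)$-vector},\ \|x\|\le1/a\}$ form a grading of $E$.
\end{thm}

\begin{proof}
Fix $L$ and $\delta$, and take $a_0$ at least as large as in Proposition \ref{sep}. Let $2y_l+x_l\in R_{a_l,b_l}$ be as in (G1). Applying that proposition to every pair and intersecting, we get disjoint sets $G_l$ with $\|y_l-G_ly_l\|\le L\delta$. By \eqref{pq},
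\[
\Big\|\sum_{l\le L}(2y_l+x_l)\Big\|\le2CL^{1/p}+2L^2\delta+L/a_0.
\]
Choosing first $L$, then $\delta$, and then $a_0$ gives (G1).

For (G2) take $\eta=\vp^{-1}(a)$. Given the array $u$, pass to an infinite set for which there are successive finite intervals $I_k$ with $\|u^i_k-I_ku^i_k\|\le1/(an)$. Proposition \ref{exist} applies to $y^i_k=\frac12I_ku^i_k$, and $\|u_s-2y_s\|\le1/a$.
\end{proof}

\section{Arrays in uniformly convex spaces}

In this section we extract an array from an arbitrary bounded map on $[M]^n$, with a bound independent of $n$. We begin with a result of Pisier \cite{P2}. We include the short proof available for uniformly convex spaces, which goes through the resolvent argument of T. Kato \cite{Ka}.

\begin{lem}\label{pisier}
Let $Z$ be uniformly convex. There is $K_0$ such that for every product $\Omega=\Omega_1\times\dots\times\Omega_n$ of finite probability spaces and every $F:\Omega\to Z$,
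\[
\Big\|\sum_{i=1}^n\big(\E(F\mid\omega_i)-\E F\big)\Big\|_{L_2(\Omega;Z)}\le K_0\|F\|_{L_2(\Omega;Z)}.
\]
\end{lem}

\begin{proof}
The spaces $L_2(\mu;Z)$ have a common modulus of convexity \cite{Day}. The complexification of $Z$ can be normed as a subspace of one of them, so we may assume that $Z$ is complex. Choose $\gamma\in(0,1)$, independent of $\Omega$, such that $\|\frac12(x+y)\|\le1-\gamma$ for all $x,y$ in the unit ball of $L_2(\Omega;Z)$ with $\|x-y\|\ge1$. If $P$ is a contractive projection, then $\|Px\|\le\|\frac12(x+Px)\|$, and it follows that $\|I-P\|\le2-\gamma$.

Let $P_j$ be integration in the $j$th variable, and write $A=\sum_j(I-P_j)=\sum_{d=0}^nd\Delta_d$, where the $\Delta_d$ are the spectral projections. The operator to be bounded is $\Delta_1$. For $t>0$,
\[
e^{-tA}=\prod_j\big(e^{-t}I+(1-e^{-t})P_j\big)
\]
is a convex combination of contractive projections. Hence $\|I-e^{-tA}\|\le2-\gamma$ and $\|(I+e^{-tA})^{-1}\|\le1/\gamma$. For real $\tau\ne0$ and $t=\pi/|\tau|$ we have
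\[
(A-i\tau)\int_0^te^{i\tau v}e^{-vA}\,dv=I+e^{-tA},
\]
so $\|(A-i\tau)^{-1}\|\le\pi/(\gamma|\tau|)$. Put $\sigma=\gamma/(2\pi)$. A Neumann series gives $\|(\lambda-A)^{-1}\|\le1/(\sigma|\tau|)$ on the curve $\Gamma$ formed by the points $\lambda=\sigma|\tau|+i\tau$.

Let $z=(\pi+1)/\sigma+i\beta$ with $|\beta|\le\pi$. Then $|e^{-z\lambda}|\le e^{-|\tau|}$ on $\Gamma$. The function $\lambda(\lambda-A)^{-1}$ is holomorphic at $0$, and by residues, with $\Gamma$ oriented downwards,
\[
Ae^{-zA}=\frac1{2\pi i}\int_\Gamma\lambda e^{-z\lambda}(\lambda-A)^{-1}\,d\lambda .
\]
So $\|Ae^{-zA}\|$ is bounded in terms of $\gamma$. Finally, $\Delta_1=\frac1{2\pi}\int_{-\pi}^\pi e^zAe^{-zA}\,d\beta$.
\end{proof}

\subsection{Reduction from $n$ indices to one}

\begin{thm}\label{reduce}
Let $Z$ be uniformly convex. There is $K\ge1$ such that for every $n$, every $F:[M]^n\to B_Z$ and every $\eps>0$ there are $N\subseteq M$ and vectors $w^i_k$ $(i\le n,\ k\in N)$ with the following properties.

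\noindent (a) $w^i_k\in\conv\{F(s):s_i=k\}$, and $(w^i_k)_k$ converges weakly to some $w^i$.

\noindent (b) The array $v^i_k=w^i_k-w^i$ has size at most $K$.

\noindent (c) If $Q:Z\to X$ is an operator and $u$ is an array with $QF(s)=u_s$ for all $s\in[M]^n$, then $\|Qv^i_k-u^i_k\|\le\eps\|Q\|$ for all $i\le n$ and $k\in N$.
\end{thm}

\begin{proof}
Let $K=K_0+1$, and take $\eta>0$ with $3n^2\eta\le1$ and $2n\eta\le\eps$. For nonempty finite sets $A_1<\dots<A_n$ in $M$, let $F(A_1,\dots,A_n)$ be the average of $F$ over their product.

\begin{claim}
After shrinking $M$, there is $L$ such that
\begin{equation}\label{switch}
\|F(A_1,\dots,A_i,\dots,A_n)-F(A_1,\dots,A_i',\dots,A_n)\|\le\eta
\end{equation}
whenever $A_1<\dots<A_i<A_i'<A_{i+1}<\dots<A_n$ and $\#A_i=\#A'_i=L$.
\end{claim}

\begin{proof}[Proof of Claim]
Let $\delta>0$ be the modulus of convexity of $Z$ at $\eta$, and choose $h$ with $2(1-\delta)^h\le\eta$. For $i\le n$ and $0\le l\le h$, consider the instances of \eqref{switch} in which $\#A_i=\#A'_i=2^l$ and the other sets are singletons. By Ramsey's theorem we may assume that for each $(i,l)$ they are all true or all false.

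Fix $i$. If they were false for every $l\le h$, induction on $l$ would show that every average over $2^l$ values of the $i$th index has norm at most $(1-\delta)^l$. For $l=h$ this makes \eqref{switch} true, a contradiction. So they are true for some $l\le h$. Cutting sets of cardinality $L=2^h$ into sets of cardinality $2^l$, and averaging also over the other indices, gives the Claim.
\end{proof}

Cut $M$ into consecutive blocks of $2nL+1$ elements, and let $N$ consist of their middle elements. For $k\in N$ and $i\le n$ choose sets $A_j$ $(j\ne i)$ of cardinality $L$ in the block of $k$, with $A_1<\dots<A_{i-1}<\{k\}<A_{i+1}<\dots<A_n$, and put
\[
w^i_k=F(A_1,\dots,A_{i-1},\{k\},A_{i+1},\dots,A_n).
\]
Shrinking $N$, we obtain (a).

Let $B_1<\dots<B_n$ be subsets of $N$ of cardinality $L$, and let $k\in B_i$. Replace $B_j$ by $A_j$ successively for $j=i-1,\dots,1$ and then for $j=i+1,\dots,n$. Each step is an instance of \eqref{switch}, so
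\begin{equation}\label{local}
\|F(B_1,\dots,B_{i-1},\{k\},B_{i+1},\dots,B_n)-w^i_k\|\le n\eta .
\end{equation}
Let $B'_1<\dots<B'_n$ be a second such system, with $B_n<B'_1$. Replacing $B_j$ by $B'_j$ for $j=n,\dots,1$, and then averaging \eqref{local} over $B'_i$, we see that $F(B_1,\dots,B_n)$ is within $2n\eta$ of $L^{-1}\sum_{k\in B'_i}w^i_k$. Letting $\min B'_1\to\infty$ gives
\begin{equation}\label{mean}
\|F(B_1,\dots,B_n)-w^i\|\le2n\eta .
\end{equation}
Now apply Lemma \ref{pisier} on $B_1\times\dots\times B_n$. By \eqref{local} and \eqref{mean}, this product contains an $s$ with $\|v_s\|\le K_0+3n^2\eta\le K$. Thus every infinite subset of $N$ contains such an $s$, and Ramsey's theorem gives (b) on a smaller $N$.

For (c), let $A_j$ be one of the sets used to define $w^i_k$. Applying $Q$ to \eqref{switch} and letting $\min A'_j\to\infty$, we get $\|L^{-1}\sum_{l\in A_j}u^j_l\|\le\eta\|Q\|$. Hence $\|Qw^i_k-u^i_k\|\le n\eta\|Q\|$. Taking weak limits gives $\|Qw^i\|\le n\eta\|Q\|$, and (c) follows.
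\end{proof}

We draw two consequences. The first concerns norming functionals.

\begin{cor}\label{norming}
Suppose that $X^*$ is uniformly convex. There is $c_1>0$ such that for every normalized weakly null sequence $(z_k)$ in $X$ and every $\eta>0$ there is an array $(g^i_k)_{i\le n,\,k\in N}$ in $X^*$, of size at most $1$ and mesh at most $\eta$, with
\[
g_s(z_s)\ge c_1\|z_s\|>0\qquad(s\in[N]^n).
\]
\end{cor}

\begin{proof}
We may assume that $(z_k)$ is $2$-basic. Let $m$ be given by Lemma \ref{mesh} for $X^*$ and $\eta$. By \eqref{james} there is $n$ with $\|z_s\|\ge2(2m+3)$ for all $s\in[\N]^n$. Choose $F(s)\in B_{X^*}$ with $F(s)(z_s)=\|z_s\|$. By Ramsey's theorem there is $M$ such that each function $s\mapsto F(s)(z_{s_i})$ varies by at most $1/n$ on $[M]^n$.

Apply Theorem \ref{reduce} to $F$ on $[M]^n$. By (a), $\sum_iw^i_{s_i}(z_{s_i})\ge\|z_s\|-1$ for $s\in[N]^n$. Since $(z_k)$ and the rows of $v$ are weakly null, we can shrink $N$ so that $|w^i(z_k)|\le1/n$ and $|v^i_k(z_l)|\le1/n^2$ for all $k\ne l$ in $N$.

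Apply Lemma \ref{mesh} to $v/K$, and let $g$ be one half of the resulting array. As $|v^i_k(z_k)|\le2$, we have
\[
2Kg_s(z_s)\ge\|z_s\|-3-2m\ge\tfrac12\|z_s\| .
\]
So $c_1=1/(4K)$ works.
\end{proof}

The second consequence concerns liftings.

\begin{defn}
A space $X$ is \emph{controlled by} a space $E$ if there are a superreflexive space $Z$, a surjective operator $Q:Z\to X$, an operator $T:Z\to E$, and constants $C$ and $0<\theta\le1$ such that
\begin{equation}\label{control}
\|Qz\|\le C\|z\|^{1-\theta}\|Tz\|^\theta\qquad(z\in Z).
\end{equation}
\end{defn}

Such an $X$ is superreflexive, and every superreflexive space is controlled by itself. The relation is unaffected by equivalent renormings. It passes to subspaces $Y$ of $X$, by restriction to $Q^{-1}(Y)$, and to quotients of $X$, by composition.

\begin{cor}\label{transfer}
If $X$ is controlled by a space with a grading, then $X$ has a grading.
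\end{cor}

\begin{proof}
Renorm $Z$ and rescale $T$ so that $Z$ is uniformly convex, $B_X\subseteq Q(B_Z)$ and $\|T\|\le1$. Let $K$ be the constant of Theorem \ref{reduce} and let $(R^E_{a,b})$ be the grading of $E$. Put
\[
R_{a,b}=\{2KQz+x: z\in B_Z,\ Tz\in R^E_{a,b},\ \|x\|\le1/a\}.
\]
Property (G1) follows by applying \eqref{control} to the average of the vectors $z$ involved.

For (G2), fix $a$. Let $\eta_0$ be given by (G2) in $E$, let $m$ be given by Lemma \ref{mesh} for $Z$ and $\eta_0$, and put $\eta=1/(2am)$. Let $u$ be an array in $X$ with $n$ rows, of size at most $1$ and mesh at most $\eta$. Choose $F(s)\in B_Z$ with $QF(s)=u_s$. Theorem \ref{reduce} gives an array $v$ of size at most $K$ with $\|Qv^i_k-u^i_k\|\le1/(2an)$.

Apply Lemma \ref{mesh} to $v/K$, and let $z=(z^i_k)$ be one half of the resulting array. It has size at most $1$ and mesh at most $\eta_0$, and
\[
\|u_s-2KQz_s\|\le\frac1{2a}+m\eta=\frac1a .
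\]
By (G2) for the array $(Tz^i_k)$, there are $b$ and $N$ with $Tz_s\in R^E_{a,b}$, and hence $u_s\in R_{a,b}$, for all $s\in[N]^n$.
\end{proof}

\section{Distortion of graded spaces}

We now build the distorting norms. We define a set of sums which meets every subspace in a vector of large norm, and show that every array of functionals with small mesh has a sum which acts boundedly on this set. By Corollary \ref{norming}, such functionals also norm a vector in every subspace.

\subsection{Rapidly increasing sums}

In this subsection $X$ is separable and infinite dimensional, $X^*$ is uniformly convex, and $(R_{a,b})$ is a grading of $X$. The constants $c,q$ are those of \eqref{james} for $X$. Fix dense sequences $(x_l)$ in $X$ and $(x^*_l)$ in $X^*$, and put
\[
R'_{a,b}=\{y\in R_{a,b}\cap B_X:|x^*_l(y)|\le1/b\text{ for all }l\le b\}.
\]

\begin{defn}
For $r\in\N$, let $W_r$ be the set of sums $y_1+\dots+y_r$ for which there are integers $a_1<\dots<a_{r+1}$ and $b_j\ge a_j$ with
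\[
y_j\in R'_{a_j,b_j}\qquad\text{and}\qquad\min_{l\le a_{j+1}}\|y_j-x_l\|\le1/r\qquad(j\le r).
\]
\end{defn}

\begin{lem}\label{large}
Every infinite dimensional closed subspace $Y$ of $X$ contains some $w\in W_r$ with $\|w\|\ge\frac c2r^{1/q}$.
\end{lem}

\begin{proof}
Let $(z_k)$ be a normalized weakly null $2$-basic sequence in $Y$. Given $a$, take $\eta$ from (G2) and $n$ with $cn^{1/q}\ge1/\eta$. By Ramsey's theorem there are $M$ and $\lambda$ with $\lambda/2\le\|z_s\|\le\lambda$ for all $s\in[M]^n$, and $\lambda\ge1/\eta$ by \eqref{james}. Apply (G2) to the array $u^i_k=z_k/\lambda$. Taking successive sets $s$, we obtain for some $b$ a weakly null sequence in $Y\cap R_{a,b}$ with norms in $[1/2,1]$. It lies eventually in $R'_{a,b}$.

Start with $a_1=1$. Given $a_j$, pick $y_j$ far along the sequence associated with $a_j$, and then choose $a_{j+1}$ large enough for the approximation of $y_j$. We can arrange that $(y_j)_{j\le r}$ is $2$-basic, and \eqref{james} gives the estimate.
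\end{proof}

\begin{lem}\label{small}
Let $(g^i_k)_{i\le n,\,k\in M}$ be an array in $X^*$ of size at most $1$ and mesh at most $1/r$. Then there is $s\in[M]^n$ such that $|g_s(w)|\le3$ for every $w\in W_r$.
\end{lem}

\begin{proof}
Put $\delta=1/(nr)$ and $\rho_{a,b}(g)=\sup\{|g(y)|:y\in R'_{a,b}\}$, with $\sup\emptyset=0$. Shrinking $M$, we assume that $\lim_k\rho_{a,b}(g^i_k)$ exists for all $a,b,i$. There is $a_*$ such that
\begin{equation}\label{tail}
\lim_k\rho_{a,b}(g^i_k)<\delta\qquad(i\le n,\ b\ge a\ge a_*).
\end{equation}
Otherwise, take $L$ and $a_0$ from (G1) for $\delta/2$. We could then find one row $i$, pairs $(a_l,b_l)_{l\le L}$ as in (G1), one index $k$, and vectors $y_l\in R_{a_l,b_l}$ with $g^i_k(y_l)>\delta/2$ for all $l$. As $\|g^i_k\|\le1$, this contradicts (G1).

Consider the sets
\[
\Sigma^i_k=\{(a,b):b\ge a\ge a_*,\ \rho_{a,b}(g^i_k)\ge\delta\}.
\]
Each of them is finite, since the density of $(x^*_l)$ gives $\max_{a\le b}\rho_{a,b}(g)\to0$ as $b\to\infty$ for every fixed $g$. By \eqref{tail}, each pair $(a,b)$ belongs to only finitely many of them. We can therefore choose $s_1<\dots<s_n$ so that the sets $\Sigma^i_{s_i}$ are pairwise disjoint. Taking $s_1$ large, we also have $|g_s(x_l)|\le1/r$ for all $l\le a_*$.

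Let $w=y_1+\dots+y_r\in W_r$. If $a_j\ge a_*$, then $(a_j,b_j)$ belongs to at most one $\Sigma^i_{s_i}$, so $|g_s(y_j)|\le1/r+n\delta=2/r$. If $a_{j+1}\le a_*$, then $y_j$ is within $1/r$ of some $x_l$ with $l\le a_*$, and again $|g_s(y_j)|\le2/r$. At most one $j$ satisfies $a_j<a_*<a_{j+1}$, and for it $|g_s(y_j)|\le1$. Summing gives $|g_s(w)|\le3$.
\end{proof}

\begin{thm}\label{distort}
There is $c_2>0$ such that for every $r\ge3$ the formula
\[
|x|_r=\sup\{f(x):f\in B_{X^*},\ |f(w)|\le3\text{ for all }w\in W_r\}
\]
defines an equivalent norm which distorts $X$ by at least $c_2r^{1/q}$.
\end{thm}

\begin{proof}
Since $W_r\subseteq rB_X$, we have $\frac3r\|x\|\le|x|_r\le\|x\|$. Let $Y$ be an infinite dimensional closed subspace. Lemma \ref{large} gives $w\in Y$ with $|w|_r\le3$ and $\|w\|\ge\frac c2r^{1/q}$.

Apply Corollary \ref{norming} with $\eta=1/r$ to a normalized weakly null sequence $(z_k)$ in $Y$, and Lemma \ref{small} to the resulting array. This gives $s$ with $|z_s|_r\ge g_s(z_s)\ge c_1\|z_s\|>0$. Comparing $z_s/\|z_s\|$ with $w/\|w\|$ proves the theorem with $c_2=cc_1/6$.
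\end{proof}

\subsection{Main result}

We need the following facts on the complex method, for a compatible couple $(X_0,X_1)$ and $0<\theta<1$. Replacing $X_0$ and $X_1$ by the closures of their intersection does not change $X_\theta=[X_0,X_1]_\theta$ \cite[Theorem 4.2.2]{BL}, so we assume that the intersection is dense in both.

\noindent (I1) If $X_1$ is uniformly convex, then so is $X_\theta$ \cite{CR}.

\noindent (I2) If $0<\alpha,\beta<1$ and $\theta=(1-\beta)\alpha+\beta$, then $X_\theta=[X_\alpha,X_1]_\beta$ (\cite[Theorem 4.6.1]{BL} and \cite{Cw}).

\noindent (I3) There are probability measures $\mu_0,\mu_1$ on $\mathbb R$ such that every $f$ in Calder\'on's space $\mathcal F(X_0,X_1)$ satisfies \cite[Lemma 4.3.2]{BL}
\[
\|f(\theta)\|_{X_\theta}\le\Big(\int\|f(it)\|_{X_0}\,d\mu_0\Big)^{1-\theta}\Big(\int\|f(1+it)\|_{X_1}\,d\mu_1\Big)^\theta .
\]

\noindent (I4) A complex K\"othe function space which is $p$-convex and $p'$-concave with constants one, where $1<p<2$ and $1/p+1/p'=1$, has the form $[X_0,L_2]_\theta$ with $\theta=2/p'$ \cite{P1}.

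\begin{thm}\label{main}
Every separable infinite dimensional space $X$ controlled by a superreflexive space with an unconditional finite dimensional decomposition is arbitrarily distortable. This applies in each of the cases (1), (2) and (3) of the Introduction.
\end{thm}

\begin{proof}
Arbitrary distortability is an isomorphic invariant, so we may assume that $X^*$ is uniformly convex. Then $X$ has a grading by Theorem \ref{ufdd} and Corollary \ref{transfer}, and Theorem \ref{distort} proves the first assertion. Case (3) follows, because control passes to subspaces and quotients.

In case (2), we may assume by (I1) and (I2) that $X_0$ is uniformly convex. As in \cite{Da}, we use $L_2$ norms on the boundary of the strip. Let $Z$ be the closure of the boundary values of $\mathcal F(X_0,H)$ in the uniformly convex space
\[
L_2(\mu_0;X_0)\oplus_2L_2(\mu_1;H),
\]
and let $T$ be the projection on the second summand. By (I3), evaluation at $\theta$ extends to an operator $Q:Z\to[X_0,H]_\theta$ satisfying \eqref{control}. It is onto by the definition of the interpolation space. Hence $[X_0,H]_\theta$, and with it $X$, is controlled by a Hilbert space.

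In a witness $(Z,Q,T)$ for $X$, replace $Z$ by the closed span of a bounded sequence whose image is dense in $B_X$. Then $Q$ is still onto and $T$ has separable range. So $X$ is controlled by $\ell_2$.

In case (1), the same reduction shows that $X$ is a quotient of a separable subspace of the lattice. We may therefore take the lattice to be separable. It can be represented as a K\"othe function space and renormed to be $p$-convex and $p'$-concave with constants one for some $1<p<2$ \cite[Sections 1.b, 1.d and 1.f]{LT}. By (I4) its complexification is a space as in (2), and the lattice is a real subspace of it.
\end{proof}

\begin{rem}\mbox{}

\noindent 1. Separability is used in the definition of $W_r$. We do not settle Maurey's question for nonseparable lattices.

\noindent 2. We do not know whether every separable superreflexive space has a grading. By Corollary \ref{transfer} and Theorem \ref{distort}, a positive answer would make all infinite dimensional spaces in this class arbitrarily distortable.
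\end{rem}

\end{document}
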